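\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[cm]{fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conv}[thm]{Convention}
\numberwithin{equation}{section}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ac}{ac}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\spec}{Spec}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fun}{\longrightarrow}
\newcommand{\efun}{\longmapsto}
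\newcommand{\sub}{\subseteq}
\newcommand{\e}{\epsilon}

\begin{document}

\title[Specialization of birational types]{Generic translations and specialization of birational types in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In residue characteristic $0$, the Hrushovski-Kazhdan integral shows that the alternating sum of the birational types of the strata of a strictly semistable model depends only on the birational type of its generic fiber. We prove this in dimension at most $4$ over every discrete valuation ring with algebraically closed residue field. In particular, rationality specializes in smooth proper families of threefolds and fourfolds in positive and in mixed characteristic. In arbitrary dimension we prove the invariance of the coefficient of every birational type that is not of the form $Z \times \PP^2$. Birational types are taken in the strict sense, not up to inseparable extensions, and no resolution or factorization hypothesis is made.
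\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Motivic integration is one of the main tools for following birational invariants through a degeneration. In the theory of Hrushovski and Kazhdan~\cite{HK}, a definable subset of an algebraically closed valued field is moved by fiberwise translations onto a union of open polydiscs, and its integral is the class of the set that parametrizes these polydiscs. A syntactical account of the translations, there called special bijections, is given by Yin~\cite{Yin}. Their centers are averages of roots of polynomials, and the construction requires residue characteristic $0$.

A central geometric consequence of the theory is the following. Let $R_0$ be a discrete valuation ring with residue field $k$ and let $\X$ be a proper strictly semistable $R_0$-scheme of relative dimension $n$. The closed strata $D_\sigma$ of its special fiber correspond to the simplices $\sigma$ of its dual complex. The \emph{birational motivic volume} of $\X$ is the element
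\begin{equation}\label{vol}
\Vol(\X) = \sum_{\sigma} (-1)^{\dim \sigma} [D_\sigma \times \PP^{\dim \sigma}]
\end{equation}
of the free abelian group on the birational types of $n$-dimensional $k$-varieties. If $k$ has characteristic $0$ then $\Vol(\X)$ depends only on the birational type of the generic fiber. Kontsevich and Tschinkel~\cite{KT} proved this by weak factorization, after Nicaise and Shinder~\cite{NS} had treated stable birational types. Nicaise and Ottem~\cite{NO} derived it from the Hrushovski-Kazhdan integral. For smooth $\X$ the volume is the type of the special fiber, and hence rationality specializes in smooth proper families.

None of these proofs applies when $k$ has positive characteristic. What is classical is that the coefficient of a type that is not ruled is an invariant. This goes back to Abhyankar~\cite{Abh} and underlies the theorem of Matsusaka and Mumford~\cite{MM}. For rational threefolds in families over a field, de Fernex and Fusi~\cite{dFF} proved specialization to those fibers that are separably rationally connected. There are also invariants coarser than the stable birational type, built from $R$-equivalence; see Hotchkiss-Stapleton~\cite{HS}.

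Call a birational type \emph{twice ruled} if it is of the form $[Z \times \PP^2]$. Let $\X$, $\Y$ be as above, with birational and geometrically integral generic fibers. With no assumption on the characteristics of $R_0$ and $k$, we shall prove:
\begin{itemize}
 \item For every $n$, each type that is not twice ruled has the same coefficient in $\Vol(\X)$ and in $\Vol(\Y)$ (Theorem~\ref{once}).
 \item If $k$ is algebraically closed and $n \leq 4$, or if $k$ is perfect and $n \leq 3$, then $\Vol(\X) = \Vol(\Y)$ (Theorem~\ref{main}).
 \item Consequently, geometric birational types specialize in smooth proper families of dimension at most $4$ over any noetherian base (Corollary~\ref{special}).
\end{itemize}
For example, a smooth projective rational fourfold over $\overline{\Q}$ has rational reduction at every place of good reduction. We do not settle the twice ruled coefficients for $n \geq 5$, and we do not assign a volume to a variety that has no strictly semistable model.

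The idea is to replace translations by chosen centers with translations by a generic element of a polydisc, which exist in every characteristic. The proof has three steps.
\begin{itemize}
 \item\emph{Step~1.} As the polydisc grows, generic translation moves a divisorial valuation along a path to the skeleton of $\X$. This is Berkovich's retraction~\cite{Ber}. The valuative radius at which the valuation starts to move will be called its depth. At that radius the translations induce a nontrivial action of a vector group on the residue field (Lemma~\ref{action}).
 \item\emph{Step~2.} Along a path whose residue fields are not twice ruled, such an action must be tangent to the path. It follows that the depth with respect to any model has no positive local maximum there, and that the residue field cannot change in the direction of increasing depth (Proposition~\ref{convex}). We use this to match the critical points of the two depth functions on the two skeleta, which gives Theorem~\ref{once}.
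 \item\emph{Step~3.} The same translations give a homotopy, which shows that $\Vol(\X)$ and $\Vol(\Y)$ agree once types that are isomorphic in the birational category of Kahn and Sujatha~\cite{KS} are identified (Proposition~\ref{coarse}). In low dimension this category separates the twice ruled types.
\end{itemize}

The sections are arranged as follows. Notation is fixed in Section~\ref{s:prelim}. One-parameter families of valuations are analyzed in Section~\ref{s:rays}. Step~1 is carried out in Section~\ref{s:trans}. Section~\ref{s:vector} contains the algebra needed for Step~2, which occupies Section~\ref{s:once}. Step~3 is the subject of Sections~\ref{s:cat} and~\ref{s:low}.

The main new ingredient is Step~2. The passage to associated graded actions in Section~\ref{s:vector} is a familiar device in affine algebraic geometry; see~\cite{DHM}. The idea of lifting~\eqref{vol} to a complex over the birational category is due to Hotchkiss and Stapleton~\cite{HS}. Proposition~\ref{coarse} is a version of their invariance theorem, which we prove directly in the form that is needed here.

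\section{Preliminaries}\label{s:prelim}

Let $R_0$ be a discrete valuation ring with uniformizer $\pi$ and residue field $k$.

\begin{defn}
A \emph{chart} of an $R_0$-scheme is an affine open subset $U = \spec A_0$ together with an \'etale morphism
\[
U \fun \spec R_0[y_0, \ldots, y_m, y_{m+1}^{\pm 1}, \ldots, y_n^{\pm 1}] / (y_0 \cdots y_m - \pi)
\]
such that, for every nonempty $J \sub \{0, \ldots, m\}$, the locus in $U$ where all $y_j$ with $j \in J$ vanish is irreducible. A \emph{model} is a proper flat $R_0$-scheme $\X$ whose generic fiber is geometrically integral of dimension $n$ and whose special fiber $\X_k$ is covered by charts.
\end{defn}

This is the usual notion of strict semistability. Every point of $\X_k$ lies in a chart in which $y_0, \ldots, y_m$ all vanish at that point. A \emph{stratum} is a connected component of an intersection of irreducible components of $\X_k$. The strata are smooth and proper over $k$, and they correspond to the simplices of the dual complex $\Delta(\X)$. If $\tau$ is a face of $\sigma$ then $D_\sigma \sub D_\tau$.

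We identify birational types with finitely generated extensions of $k$ up to $k$-isomorphism. Such a field is \emph{ruled} if it has the form $L(t)$ with $k \sub L$ and $t$ transcendental over $L$, and \emph{twice ruled} if $L$ can in turn be chosen ruled.

\begin{conv}
We fix a valued extension $(K, v)$ of $\Frac R_0$, with valuation ring $R$, value group $\R$, and residue field $k$, that is maximally complete and has a cross-section $\gamma \efun \pi^\gamma$ with $\pi^1 = \pi$. To obtain it, adjoin compatible roots of $\pi$ and of transcendental elements whose values form a basis of $\R/\Q$, and pass to a maximal immediate extension. In particular $K$ is defectless. The function field of $\X_K$ is denoted by $F$. Given a chart, we write $A = A_0 \otimes_{R_0} R \sub F$. If $\Y$ is a second model with birational generic fiber then the function field of $\Y_K$ is identified with $F$.
\end{conv}

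\begin{defn}
Let $E/K$ be finitely generated and let $z$ be a real valuation on $E$ that extends $v$. Its residue field is denoted by $k(z)$. For $f \in E^\times$ let $\ac_z(f)$ be the residue of $\pi^{-z(f)} f$. A \emph{Gauss basis} for $z$ is a transcendence basis $g = (g_i)$ of $E/K$ such that the $\ac_z(g_i)$ are algebraically independent over $k$. If there is one then $z$ is \emph{divisorial}.
\end{defn}

The value of a polynomial in a Gauss basis is the least value of its terms. By Abhyankar's inequality, the restriction of a divisorial valuation to an intermediate field is divisorial. Sets of valuations carry the topology of pointwise convergence.

Let $z$ be a divisorial valuation on $F$. Its center on $\X$ lies in a smallest stratum $D_\sigma$. The values of local equations of the components of $\X_k$ through the center are the barycentric coordinates of a point $\rho_\X(z)$ in the interior of $\sigma$.

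We recall the skeleton of $\X$ from~\cite[\S 5]{Ber}. Let $a$ be in the interior of $\sigma$ and take a chart in which $y_0, \ldots, y_m$ all vanish at the generic point of $D_\sigma$. There is exactly one valuation centered at that point that lies over $a$ and has $y_1, \ldots, y_n$ as a Gauss basis. We denote it again by $a$. Its residue field is
\begin{equation}\label{skel}
k(a) = k(D_\sigma)(t_1, \ldots, t_{\dim \sigma}).
\end{equation}
This embeds $\Delta(\X)$ homeomorphically into the space of divisorial valuations, and $y_1, \ldots, y_n$ is a Gauss basis at every point of the closed simplex $\sigma$.

All polyhedra below are given by inequalities with rational linear parts, and \emph{piecewise affine} maps are continuous and have rational linear parts. For $f \in F^\times$ the function $a \efun a(f)$ on $\Delta(\X)$ is piecewise affine: it is continuous, and on $\sigma$ it is given by a slope of the Newton polygon of the minimal polynomial of $f$ over $K(y_1, \ldots, y_n)$.

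\begin{rem}\label{pl}
Let $(z_a)$ be a family of divisorial valuations on $F$, parametrized by a compact polyhedron, such that each function $a \efun z_a(f)$ is piecewise affine. Then $a \efun \rho_\X(z_a)$ is piecewise affine. Indeed, $z_a$ is centered in a given chart exactly when it is nonnegative on a finite set of generators of $A_0$. This defines a closed subpolyhedron, on which the coordinates of $\rho_\X(z_a)$ are $z_a(y_0), \ldots, z_a(y_m)$.
\end{rem}

\section{Some structural properties of rays}\label{s:rays}

In this section $E$ is any finitely generated extension of $K$.

\begin{defn}
A \emph{ray} is a family $(z_\e)_{0 \leq \e < \e_0}$ of divisorial valuations on $E$ with a common Gauss basis such that, for each $f \in E^\times$, the function $\e \efun z_\e(f)$ is affine with rational slope for all sufficiently small $\e \geq 0$.
\end{defn}

The slope depends only on $\ac_{z_0}(f)$ and defines a valuation $w$ on $k(z_0)$ that is trivial on $k$. We call $w$ the \emph{direction} of the ray, and we regard proportional directions as the same. The ray is \emph{moving} if $w \neq 0$. Let $\nu$ be the composite of $z_0$ and $w$; thus $\nu(f) \in \R \times \Q$ records the germ of $z_\e(f)$. Let $Q(w)$ be the fraction field of the graded ring $\gr_w k(z_0)$ and let $\ini(f) \in Q(w)$ be the initial form of $\ac_{z_0}(f)$.

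Relations among initial forms persist along the ray: for a polynomial $P$ over $k$,
\begin{equation}\label{persist}
P(\ini f_1, \ldots, \ini f_r) = 0 \quad \Longrightarrow \quad P(\ac_{z_\e} f_1, \ldots, \ac_{z_\e} f_r) = 0 \text{ for all small } \e > 0.
\end{equation}
To see this we may assume that $z_0(f_i) = 0$ and that $P$ is homogeneous for the weights given by the slopes. Lift the nonzero coefficients of $P$ to $R$. The terms of $P(f_1, \ldots, f_r)$ then have a common $\nu$-value and their sum has a larger one, so the same holds for $z_\e$.

Let $g$ be the common Gauss basis and $E_0 = K(g)$. By~\eqref{persist} the $\ini(g_i)$ are algebraically independent. So $\nu$ is monomial on $E_0$ and satisfies equality in Abhyankar's inequality over $K$. In particular, for a moving ray, $w$ is discrete, its residue field $k(w)$ is finitely generated of transcendence degree one less than that of $k(z_0)$, and
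\[
Q(w) = k(w)(t).
\]

\begin{lem}\label{ray}
Let $(z_\e)$ be a ray with direction $w$.
\begin{enumerate}
 \item Let $S \sub E^\times$ be finite. For all small $\e > 0$ there is a $k$-isomorphism $Q(w) \fun k(z_\e)$ that sends $\ini(f)$ to $\ac_{z_\e}(f)$ for every $f \in S$.
 \item A transcendence basis with algebraically independent initial forms is a Gauss basis for all small $\e \geq 0$. The restriction of the ray to an intermediate field of $E/K$ is a ray for small $\e$.
 \item Two rays with the same $z_0$ and the same slopes coincide for small $\e$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), enlarge $S$ so that it contains $g$ and $\ini(S)$ generates $Q(w)$. The ideal of relations among $\ini(S)$ is finitely generated, so~\eqref{persist} gives a homomorphism $k[\ini(S)] \fun k(z_\e)$ for small $\e$. It does not lower the transcendence degree, hence it is injective and extends to $Q(w)$.

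Let $l = [Q(w) : k(\ini g)]$, which is the product of the ramification index and the residue degree of $\nu$ over $E_0$. It remains to show $[k(z_\e) : k(\ac_{z_\e} g)] \leq l$ for small $\e$. The generalized stability theorem~\cite{Kuh} says that a valued function field over a defectless field is defectless if equality holds in Abhyankar's inequality. Hence the henselizations with respect to $\nu$ satisfy $[E^h : E_0^h] = l$. Take any sequence of positive $\e_j \to 0$, and let $E_0^* \sub E^*$ be the ultraproducts of the valued fields $(E_0, z_{\e_j}) \sub (E, z_{\e_j})$ along a nonprincipal ultrafilter. The valuation of $E^*$ induces $\nu$ on $E$, and $E^* = E \otimes_{E_0} E_0^*$. Thus
\[
[(E^*)^h : (E_0^*)^h] \leq [E^h : E_0^h] = l.
\]
So the residue degree at $\e_j$ is at most $l$ for almost all $j$. As the sequence was arbitrary, (1) follows. Note that the displayed inequality is therefore an equality.

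The first claim of (2) follows from (1) for $\e > 0$. For $\e = 0$, a relation among angular components would give a relation among initial forms. By Abhyankar's inequality, every intermediate field has a transcendence basis with algebraically independent initial forms, which gives the second claim.

For (3), by (2) the two rays agree on $E_0$ for small $\e$. If they differ along a sequence $\e_j \to 0$, we obtain two distinct valuations on $E^*$ that agree on $E_0^*$ and induce $\nu$ on $E$. Such valuations correspond to the prime ideals of $E^h \otimes_{E_0^h} (E_0^*)^h$. By the equality just noted, this ring is a field, which is a contradiction.
\end{proof}

\begin{defn}
A \emph{path} is a family $(z_s)$ of divisorial valuations on $F$, parametrized by a compact interval, that is a moving ray on each available side of each parameter, the two directions at an interior parameter being different.
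\end{defn}

For example, a closed edge of $\Delta(\X)$ is a path.

\section{Generic translations}\label{s:trans}

Fix a model $\X$ and a chart $\spec A_0$. Let $h = (h_1, \ldots, h_n)$. By \'etaleness there is a unique $R_0$-homomorphism
\[
T : A_0 \fun A_0[[h]], \quad Tf = \sum_{\alpha} \partial_\alpha f \, h^\alpha,
\]
with $\partial_0 f = f$, $Ty_i = y_i(1 + h_i)$ for $i \geq 1$, and $Ty_0 = y_0 \prod_{i=1}^m (1 + h_i)^{-1}$. We extend the $\partial_\alpha$ linearly to $A$. By uniqueness $T$ obeys the group law $h_i + h_i' + h_i h_i'$, whence
\begin{equation}\label{law}
\partial_\beta \partial_\alpha \in \binom{\alpha + \beta}{\alpha} \partial_{\alpha + \beta} + \sum_{|\gamma| < |\alpha + \beta|} \Z \, \partial_\gamma.
\end{equation}

From now on let $E = \Frac(F \otimes_K F)$. Extend $T$ linearly over the first factor to
\[
F \otimes_{R_0} A_0 \fun F[[h]], \quad \phi \efun \sum_\alpha \phi_\alpha h^\alpha.
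\]
This map is injective, since it is the Taylor expansion on the integral scheme $\X_F$ at its tautological point. We identify $h_i$ with $y_i^{-1} \otimes y_i - 1$.

\begin{defn}
Let $z$ be a divisorial valuation on $F$ that is centered in the chart and let $s \geq 0$. Put
\[
u_z^s(\phi) = \min_\alpha \{ z(\phi_\alpha) + s |\alpha| \}, \qquad z^s(f) = u_z^s(1 \otimes f) = \min_\alpha \{ z(\partial_\alpha f) + s |\alpha| \} \quad (f \in A).
\]
We call $z^s$ the \emph{generic translate} of $z$ of radius $s$ with respect to $\X$.
\end{defn}

\begin{lem}\label{trans}
\leavevmode
\begin{enumerate}
 \item For each $\phi$ there is an $N$, independent of $z$ and $s$, such that the minimum is attained with $|\alpha| \leq N$.
 \item The function $u_z^s$ extends to a divisorial valuation on $E$ that does not depend on the chart. A Gauss basis for $z$ in the first factor together with $h$ is a Gauss basis for it.
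 \item If $s > 0$ then $k(u_z^s) = k(z)(\ac h_1, \ldots, \ac h_n)$, and the two copies of $F$ in $E$ give the same $k(u^s_z)$-point of $\X_k$ as center.
 \item We have $(z^s)^{s'} = z^{s'}$ for $s' \leq s$, and $z^0 = \rho_\X(z)$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $\phi = \sum_j g_j \otimes a_j$ with $a_j \in A_0$. As $A_0$ is noetherian, the $A_0$-module spanned by the vectors $(\partial_\alpha a_j)_j$ is spanned by those with $|\alpha| \leq N$ for some $N$. Since $z \geq 0$ on $A_0$, this gives (1).

For $s > 0$, Gauss's lemma shows that $u_z^s$ is a valuation, and its leading forms lie in $k(z)[h]$. The case $s = 0$ follows by continuity. On $F[h]$ it is a Gauss extension of $z$. Also $u_z^s(1 \otimes f - f \otimes 1) \geq s$ for $f \in A_0$. This gives (3), and (2) except for independence of the chart. Near the center of $z$, each coordinate $y_i'$ of a second chart is a unit times a monomial in $y_0, \ldots, y_m$. So $Ty_i' = y_i'(1 + H_i(h))$, where $H_i$ has no constant term and has coefficients in the local ring of the center. The expansion in the first chart is obtained from that in the second by the substitution $h_i' = H_i(h)$, which cannot decrease the minimum. By symmetry the two minima agree.

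By~\eqref{law}, $z(\partial_\beta \partial_\alpha f) + s|\beta| + s'|\alpha| \geq z^{s'}(f)$, and the terms with $\beta = 0$ realize equality. So $(z^s)^{s'} = z^{s'}$. Finally, choose the chart so that $y_0, \ldots, y_m$ vanish at the center of $z$. We have $z^0(y_i) = z(y_i)$, and $y_1, \ldots, y_n$ is a Gauss basis for $z^0$ because $1 \otimes y_i = (y_i \otimes 1)(1 + h_i)$. Hence $z^0$ is centered at the generic point of the locus $y_0 = \cdots = y_m = 0$, and so $z^0 = \rho_\X(z)$.
\end{proof}

\begin{defn}
The \emph{depth} of $z$ with respect to $\X$ is $d_\X(z) = \inf \{ s \geq 0 : z^s = z \}$.
\end{defn}

\begin{lem}\label{depth}
Let $f_1, \ldots, f_n \in A$ be a Gauss basis for $z$. Then $z^s = z$ if and only if $s \geq d_\X(z)$, and
\begin{equation}\label{depth:formula}
d_\X(z) = \max \Bigl\{ 0, \ \sup_{i, \, \alpha \neq 0} \frac{z(f_i) - z(\partial_\alpha f_i)}{|\alpha|} \Bigr\} \leq \max_i z(f_i).
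\end{equation}
We have $d_\X(z) = 0$ if and only if $z \in \Delta(\X)$. If $d = d_\X(z) > 0$ then $(z^s)_{0 \leq s \leq d}$ is a path, along which $d_\X(z^s) = s$.
\end{lem}
\begin{proof}
A Gauss basis in $A$ exists because $F = \Frac A$. Let $\delta$ be the middle term of~\eqref{depth:formula}. If $0 \leq s < \delta$ then $z^s(f_i) < z(f_i)$ for some $i$. If $s \geq \delta$ then $z^s(f_i) = z(f_i)$ for all $i$, so $z^s \geq z$ on $K[f_1, \ldots, f_n]$. Since always $z^s \leq z$ on $A$, the two valuations agree on $K(f_1, \ldots, f_n)$. A valuation of this field has finitely many extensions to $F$. So for $f \in A$ the continuous function $s \efun z^s(f)$ is constant on $[\delta, \infty)$, and it equals $z(f)$ for large $s$. This proves the first two claims. The third follows from $z^0 = \rho_\X(z)$.

By Lemma~\ref{trans}, $(u_z^s)$ is a ray on each side of each $s$, and hence so is $(z^s)$, by Lemma~\ref{ray}(2). If $d > 0$ then the supremum is attained, say for $f_i$, because $z(\partial_\alpha f_i) \geq 0$. The function $s \efun z^s(f_i)$ is concave, nondecreasing, and smaller than $z(f_i)$ for $s < d$. So it is strictly increasing on $[0, d]$. It follows that the rays are moving, that opposite directions are different, and that the $z^s$ with $s \leq d$ are distinct. Now Lemma~\ref{trans}(4) gives $d_\X(z^s) = s$.
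\end{proof}

If $d = d_\X(z) > 0$, the direction of the ray $(z^{d - \e})$ is called the \emph{$\X$-descent direction} at $z$.

An \emph{action} of the vector group $\mathbb{G}_a^n$ on a $k$-domain $B$ is a $k$-homomorphism $\theta = \sum_\alpha \theta_\alpha h^\alpha : B \fun B[h]$ such that $\theta_0$ is the identity and $\theta_\beta \theta_\alpha = \binom{\alpha + \beta}{\alpha} \theta_{\alpha + \beta}$. Let $\deg_\theta f$ be the total degree of $\theta(f)$. Then $-\deg_\theta$ extends to a valuation on $\Frac B$. If $|\alpha| = \deg_\theta f$ then $\theta_\alpha f$ is invariant.

\begin{lem}\label{action}
Let $(z_\e)$ be a ray on $F$ with direction $w$ and put $z = z_0$. Then $d_\X(z_\e)$ is continuous at $\e = 0$. Suppose that $d = d_\X(z) > 0$. Then $d_\X(z_\e) = d - \lambda \e$ for small $\e$ and some $\lambda \in \Q$. Moreover there are a domain $B$ with fraction field $k(z)$ and a nontrivial action $\theta$ on $B$ such that:
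\begin{enumerate}
 \item the $\X$-descent direction at $z$ is $-\deg_\theta$;
 \item $w(\theta_\alpha f) \geq w(f) + \lambda |\alpha|$ for all $f \in B$ and all $\alpha$, with equality for some $f \neq 0$ and $\alpha \neq 0$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose a chart that contains the center of the composite valuation $\nu$. It contains the center of $z_\e$ for all small $\e \geq 0$. Choose $f_1, \ldots, f_n \in A$ with algebraically independent initial forms. By Lemma~\ref{ray}(2), formula~\eqref{depth:formula} holds with these $f_i$ for all small $\e \geq 0$. Its terms with $|\alpha| > N$ are at most $C/N$ for a constant $C$, and each of the others is affine for small $\e$. This gives continuity. If $d > 0$, it also shows that $d_\X(z_\e)$ equals a single one of the terms for all small $\e \geq 0$.

Let $B$ be the image in $k(z)$ of the ring $\{ f \in A \otimes_R K : z(f) \geq 0 \}$. Its fraction field is $k(z)$. Since $z^d = z$, the map $f \efun \sum_\alpha \pi^{d|\alpha|} \partial_\alpha f \, h^\alpha$ induces a homomorphism $\theta : B \fun B[[h]]$. Its values are polynomials, because $d > 0$ and $z(\partial_\alpha f)$ is bounded below for each $f$. The lower order terms of~\eqref{law} acquire positive value, so $\theta$ is an action. If $z(f) = 0$ then $z^{d - \e}(f) = -\e \deg_\theta (\ac_z f)$ for small $\e$, which is (1).

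For (2), start from
\[
z_\e(\partial_\alpha f) + (d - \lambda \e)|\alpha| \geq z_\e(f).
\]
If $\theta_\alpha (\ac_z f) \neq 0$ then this is an equality at $\e = 0$, and comparing slopes gives the required inequality. The term of~\eqref{depth:formula} singled out above gives equality. In particular $\theta$ is nontrivial.
\end{proof}

\section{Interlude: actions of vector groups}\label{s:vector}

We shall use the local slice lemma, which holds in every characteristic~\cite[Chapter~I, \S 1]{Miy}. Suppose that $\mathbb{G}_a$ acts nontrivially on a domain $B$, with ring of invariants $C$. If $g \in B$ has least positive degree and $c \in C$ is the leading coefficient of $\theta(g)$, then $B[c^{-1}]$ is the polynomial ring $C[c^{-1}][g]$.

\begin{lem}\label{slice}
Let $\theta$ be a nontrivial action of $\mathbb{G}_a^n$ on $B$ and let $Z$ be the fraction field of its ring of invariants. Then $\Frac B$ is a nontrivial purely transcendental extension of $Z$. If it has transcendence degree $1$ then the residue field of $-\deg_\theta$ is $Z$.
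\end{lem}
\begin{proof}
The $n$ coordinate subgroups commute. Apply the slice lemma to each of them in turn, acting on the invariants of the preceding ones. If only one of these steps is nontrivial then $\Frac B = Z(g)$ with $g \in B$. The valuation $-\deg_\theta$ is trivial on $Z$ and negative on $g$, so it is the place at infinity.
\end{proof}

\begin{lem}\label{tangent}
Let $\theta$ be an action of $\mathbb{G}_a^n$ on $B$, where $\Frac B$ has transcendence degree $n$ over $k$. Let $w$ be a discrete valuation on $\Frac B$, trivial on $k$, whose residue field has transcendence degree $n - 1$ and is not ruled. Suppose that $\lambda$ satisfies Lemma~\ref{action}(2). Then $\lambda \neq 0$. If $\lambda > 0$ then $w = -\lambda \deg_\theta$ and $\Frac B \cong k(w)(t)$.
\end{lem}
\begin{proof}
Let $\bar B = \gr_w B$. We call its grading the weight, and we write $\bar f$ for the initial form of $f \in B$. The homogeneous fractions of weight $0$ form the field $k(w)$. By hypothesis $\theta$ induces a nontrivial action $\bar\theta$ on $\bar B$, in which $\bar\theta_\alpha$ raises the weight by $\lambda|\alpha|$.

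Consider a coordinate subgroup that acts nontrivially on $\bar B$. Its ring of invariants $C$ is graded, and the element $g$ of the slice lemma can be chosen homogeneous. Let $C'$ be obtained from $C$ by inverting the nonzero homogeneous elements and let $C'_0$ be its part of weight $0$. Suppose that some positive power of $g$ has the weight of a nonzero homogeneous $c \in C'$, and let $g^j$ be the least such power. Every homogeneous element of $C'[g]$ is a monomial times a polynomial in $g^j/c$ over $C'_0$. So $k(w) = C'_0(g^j/c)$ is ruled, contrary to assumption. Since the group of weights is cyclic, we conclude that $C$ is concentrated in weight $0$, that $g$ has nonzero weight, and that $k(w) = C'_0$.

This applies to every coordinate subgroup that acts nontrivially. Hence all homogeneous $\bar\theta$-invariants have weight $0$, and the operators $\bar\theta_\alpha$, extended to $\Frac \bar B$, are $k(w)$-linear. A top coefficient of $\bar\theta(\bar f)$ is invariant, so
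\begin{equation}\label{weight}
w(f) = -\lambda \deg_{\bar\theta} \bar f \quad \text{for all nonzero } f \in B.
\end{equation}
In particular $\lambda \neq 0$.

Suppose that $\lambda > 0$. A nonzero $\theta$-invariant has invariant initial form, so $w$ is trivial on the field $Z$ of Lemma~\ref{slice}. Applying the hypothesis to a top coefficient of $\theta(f)$, we get $0 \geq w(f) + \lambda \deg_\theta f$. By~\eqref{weight} this says $\deg_{\bar\theta} \bar f \geq \deg_\theta f$. The opposite inequality is clear, so $w = -\lambda \deg_\theta$.

Finally let $\bar f / \bar f' \in k(w)^\times$, where $w(f) = w(f')$. Choose $\alpha$ with $|\alpha| = \deg_\theta f = \deg_\theta f'$ and $\bar\theta_\alpha \bar f' \neq 0$. By linearity $\bar f / \bar f' = \bar\theta_\alpha \bar f / \bar\theta_\alpha \bar f'$, which is the residue of $\theta_\alpha f / \theta_\alpha f' \in Z$. Thus $Z \cong k(w)$, and Lemma~\ref{slice} gives $\Frac B \cong k(w)(t)$.
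\end{proof}

\section{Birational types that are not twice ruled}\label{s:once}

Fix a birational type $b$ of dimension $n$ that is not twice ruled. Let $G$ be the set of divisorial valuations on $F$ whose residue field has type $b$.

\begin{lem}\label{open}
If $z \in G$ and $d = d_\X(z) > 0$ then $z^{d - \e} \in G$ for all small $\e$.
\end{lem}
\begin{proof}
Apply Lemma~\ref{slice} to the action of Lemma~\ref{action}. Since $k(z)$ is not twice ruled, $k(z) = Z(t)$ and the descent direction has residue field $Z$. By Lemma~\ref{ray}(1), $k(z^{d - \e}) \cong Z(t)$.
\end{proof}

In the next proposition the path need not be related to the model.

\begin{prop}\label{convex}
Let $(z_s)$ be a path whose interior points lie in $G$. Let $\X$ be a model and $\delta(s) = d_\X(z_s)$. Then $\delta$ is continuous, and the following hold.
\begin{enumerate}
 \item Suppose that $\delta(s) > 0$ and that $\delta$ decreases as we leave $s$ on one side. Then the direction of the path on that side is the $\X$-descent direction at $z_s$, and $z_s \in G$, even if $s$ is an endpoint.
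 \item If $s < s' < s''$ and $\delta(s') > 0$ then $\delta(s') < \max \{ \delta(s), \delta(s'') \}$.
\end{enumerate}
\end{prop}
\begin{proof}
Continuity is part of Lemma~\ref{action}. Let $w$ be a direction of the path at a parameter $s$ with $\delta(s) > 0$. By Lemma~\ref{ray}(1), $k(w)(t)$ has type $b$. So $k(w)$ is not ruled. By Lemmas~\ref{action} and~\ref{tangent}, the corresponding slope of $\delta$ is nonzero. If it is negative then $w$ is the descent direction and $k(z_s) \cong k(w)(t)$. This proves (1).

If (2) fails then $\delta$ attains a positive maximum on $[s, s'']$ at an interior point. Its slopes there are nonzero, so it decreases on both sides. By (1) the two directions of the path at that point are the same, which contradicts the definition of a path.
\end{proof}

\begin{thm}\label{once}
Let $\X$, $\Y$ be models with birational generic fibers over an arbitrary discrete valuation ring. Every birational type that is not twice ruled has the same coefficient in $\Vol(\X)$ and in $\Vol(\Y)$.
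\end{thm}
\begin{proof}
Let $G_\X = G \cap \Delta(\X)$ and $G_\Y = G \cap \Delta(\Y)$. By~\eqref{skel}, these are unions of vertices and open edges, and the coefficients of $b$ are their Euler characteristics with compact support $\chi(G_\X)$ and $\chi(G_\Y)$.

Call $z \in G_\Y$ \emph{critical} if $d_\X(z) > 0$ and the $\X$-descent direction at $z$ is not the direction of a half-edge of $G_\Y$ issuing from $z$. Let $N_\Y$ be the set of critical points. Define $N_\X \sub G_\X$ symmetrically. We first show that $N_\Y$ is finite and
\begin{equation}\label{morse}
\chi(G_\Y) = \chi(G_\X \cap G_\Y) + |N_\Y|.
\end{equation}
By Proposition~\ref{convex}(2), on the closure of an edge of $G_\Y$ the function $d_\X$ is minimal on an interval, which is a point unless the minimum is $0$, and it is strictly monotone on either side of that interval. So we can subdivide $G_\Y$ into finitely many points and open intervals such that, on each interval, $d_\X$ is either zero, or positive and strictly monotone. The cells on which it is zero make up $G_\X \cap G_\Y$.

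Consider an interval of the other kind. By Proposition~\ref{convex}(1), none of its points is critical, its deeper endpoint lies in $G_\Y$, and it leaves that endpoint in the $\X$-descent direction. Distinct half-edges at a point have different directions, by Lemma~\ref{ray}(3). Hence these intervals correspond bijectively to the subdivision points of positive depth that are not critical. This proves~\eqref{morse}.

The same formula holds with $\X$ and $\Y$ interchanged. So it remains to construct a bijection $N_\Y \fun N_\X$. Let $z \in N_\Y$ and $d = d_\X(z)$. Let $(z^s)_{0 \leq s \leq d}$ be the path of generic translates with respect to $\X$, and measure its depth with respect to the other model:
\[
\delta(s) = d_\Y(z^s), \qquad \delta(d) = 0.
\]
Let $s_0$ be the infimum of those $s$ such that the path lies in $G$ on $[s, d]$. By Lemma~\ref{open}, $s_0 < d$. Proposition~\ref{convex} applies to $\Y$ on $[s_0, d]$.

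Suppose that $\delta(s) = 0$ for some $s \in [s_0, d)$. By Proposition~\ref{convex}(2), $\delta$ vanishes on $[s, d]$. Then near $z$ the path, which is injective, runs along a half-edge of $G_\Y$, and so it has the direction of that half-edge. This is impossible since $z$ is critical. Hence $\delta > 0$ on $[s_0,d)$, and by Proposition~\ref{convex}(2) again $\delta$ is strictly decreasing on $[s_0, d]$. Now Proposition~\ref{convex}(1) gives $z^{s_0} \in G$, and Lemma~\ref{open} forces $s_0 = 0$.

Thus $z' = z^0 = \rho_\X(z)$ lies in $G_\X$ and $d_\Y(z') > 0$. At every $z^s$ with $s < d$, the $\Y$-descent direction is that of increasing $s$. At $z'$ this is not the direction of a half-edge of $G_\X$, by Lemma~\ref{ray}(3), because $d_\X(z^s) = s$ whereas $d_\X$ vanishes on $G_\X$. So $z' \in N_\X$.

Finally, the path of generic translates of $z'$ with respect to $\Y$ is our path reversed. Indeed, parametrize both by $d_\Y$ and start from $z'$. By continuity they agree on a closed initial interval, and by Lemma~\ref{ray}(3) this interval cannot end at a point of positive depth. Hence $\rho_\Y(z') = z$. By symmetry, $\rho_\X$ and $\rho_\Y$ are mutually inverse bijections between $N_\Y$ and $N_\X$.
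\end{proof}

\begin{cor}
Let $\X$, $\Y$ be smooth models of any dimension with birational generic fibers. Then $\X_k$ and $\Y_k$ are birational, unless both are twice ruled.
\end{cor}

\section{The birational category}\label{s:cat}

In this section $k$ is perfect. Let $\C$ be the category of smooth connected $k$-varieties localized at the birational morphisms. We use two results of Kahn and Sujatha~\cite[Theorems~1.7.2 and~6.6.3]{KS}, both valid in every characteristic:
\begin{enumerate}
 \item[(a)] The projection $V \times \PP^1 \fun V$ is invertible in $\C$.
 \item[(b)] If $W$ is smooth and proper, then rational maps induce a bijection from the set of $R$-equivalence classes in $W(k(V))$ onto $\Hom_\C(V, W)$.
\end{enumerate}
A finitely generated extension $L$ of $k$ defines an object of $\C$, namely any smooth variety with function field $L$. We denote it by $L$ as well. An $L$-point of a smooth variety $W$ defines a morphism $L \fun W$.

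Let $u$ be a divisorial valuation on a field containing $F$. We write $D_\X(u)$ for the smallest stratum that contains its center, and
\[
c_\X(u) : k(u) \fun D_\X(u)
\]
for the morphism given by the center. If $a \in \Delta(\X)$ then $c_\X(a)$ is invertible, by~\eqref{skel} and (a). All inclusions between strata are denoted by $\iota$.

\begin{lem}\label{centers}
Let $(u_\e)$ be a ray on a field, and consider finitely many pairs consisting of a model $\X$ and a $K$-embedding of $F$ into that field. For all small $\e > 0$ there is a morphism $j : k(u_\e) \fun k(u_0)$ such that, for each of the pairs, $D_\X(u_\e) \sub D_\X(u_0)$ and
\[
c_\X(u_0) \circ j = \iota \circ c_\X(u_\e).
\]
\end{lem}
\begin{proof}
Let $w$ be the direction. If $w \neq 0$ then it is given by a prime divisor on a normal variety with function field $k(u_0)$. As $k$ is perfect, this variety is smooth at the generic point of the divisor. We obtain a morphism $k(w) \fun k(u_0)$, composition with which reduces points of proper varieties at $w$. If $w = 0$ we take the identity. Let $j$ be the composite
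\[
k(u_\e) \cong Q(w) \fun k(w) \fun k(u_0).
\]
Here the isomorphism is that of Lemma~\ref{ray}(1), with $S$ containing, for each pair, generators of a chart around the center of $\nu$. Evaluating these generators, we see that the center of $u_\e$ is the reduction at $w$ of the center of $u_0$.
\end{proof}

For $V \in \C$ let $|\X|(V)$ be the cell complex with one simplex $(\sigma, \xi)$ for each simplex $\sigma$ of $\Delta(\X)$ and each $\xi \in \Hom_\C(V, D_\sigma)$, the faces of which are the $(\tau, \iota \xi)$. Its points are the pairs $(a, \xi)$ with $a \in \Delta(\X)$ and $\xi : V \fun D_\X(a)$.

\begin{lem}\label{homotopy}
Let $\X$, $\Y$ be models with birational generic fibers. Then $|\X|(V)$ and $|\Y|(V)$ are homotopy equivalent, naturally in $V$.
\end{lem}
\begin{proof}
We shall use the following criterion. Let $P$ be $\Delta(\X)$ or its product with a compact interval, and let $p : P \fun \Delta(\X)$ be the projection. Suppose we are given a piecewise affine map $q$ from $P$ to the dual complex of a model $\X'$, and morphisms $m_x : D_\X(p(x)) \fun D_{\X'}(q(x))$ for $x \in P$. Suppose that along every straight segment $(x_\e)$ of rational direction in $P$ we have
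\begin{equation}\label{compat}
m_{x_0} \circ \iota = \iota \circ m_{x_\e} \quad \text{for small } \e.
\end{equation}
Then $(x, \xi) \efun (q(x), m_x \xi)$ is continuous. Indeed, cut $P$ into finitely many relatively open polyhedra on which both strata are constant. Two points of such a cell are joined inside it by a broken line with rational directions, so $m$ is constant on the cell by~\eqref{compat}. By~\eqref{compat} again, on the closure of a cell the map is $q$ followed by the characteristic map of a single simplex.

For $a \in \Delta(\X)$ put $\Phi_a = c_\Y(a) \circ c_\X(a)^{-1}$. By Remark~\ref{pl} and Lemma~\ref{centers}, the criterion yields a natural continuous map
\[
\Phi : |\X|(V) \fun |\Y|(V), \quad (a, \xi) \efun (\rho_\Y(a), \Phi_a \xi).
\]
Define $\Psi$ in the opposite direction in the same way. By symmetry it is enough to show that $\Psi\Phi$ is naturally homotopic to the identity.

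For $a \in \Delta(\X)$, let $u_a^s$ and $a^s$ be formed with respect to $\Y$. The function $d_\Y$ is bounded on $\Delta(\X)$. For, given a closed simplex and a chart of $\Y$, write the members of a common Gauss basis as quotients of elements of the corresponding ring $A$; at each point, $n$ of these $2n$ elements form a Gauss basis, and~\eqref{depth:formula} applies. Choose $s_1$ larger than a bound and let $P = \Delta(\X) \times [0, s_1]$. By Lemma~\ref{trans} and Remark~\ref{pl}, the map $q(a, s) = \rho_\X(a^s)$ is piecewise affine, and the valuations $u_a^s$ form a ray on $E$ along every short segment of rational direction.

We use the superscripts $1$ and $2$ for the centers given by the two copies of $F$ in $E$. If $s > 0$ then $c^1_\X(u_a^s)$ is invertible, by Lemma~\ref{trans}(3). Put
\[
m_{a, s} = c^2_\X(u_a^s) \circ c^1_\X(u_a^s)^{-1} \quad (s > 0), \qquad m_{a, 0} = \Psi_{\rho_\Y(a)} \circ \Phi_a.
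\]
At $s = 0$ these data give $\Psi\Phi$. At $s = s_1$ they give the identity, since for $s > d_\Y(a)$ the elements $f \otimes 1$ and $1 \otimes f$ have the same value and the same angular component.

We check~\eqref{compat}. For a segment that starts at a point with $s > 0$ it follows from Lemma~\ref{centers}. For a segment inside $s = 0$ it follows from the same property of $\Phi$ and $\Psi$. In the remaining case let $(u_\e)$ be the corresponding ray, with $u_0 = u_a^0$, and let $j$ be given by Lemma~\ref{centers} for both models and both embeddings. By the definitions of $\Phi$ and $\Psi$,
\[
c^1_\Y(u_0) = \Phi_a \circ c^1_\X(u_0), \qquad c^2_\X(u_0) = \Psi_{\rho_\Y(a)} \circ c^2_\Y(u_0).
\]
By Lemma~\ref{trans}(3), $c^1_\Y(u_\e) = c^2_\Y(u_\e)$ for $\e > 0$, and hence $c^1_\Y(u_0) \circ j = c^2_\Y(u_0) \circ j$. Therefore
\[
\iota \circ c^2_\X(u_\e) = c^2_\X(u_0) \circ j = m_{a, 0} \circ c^1_\X(u_0) \circ j = m_{a, 0} \circ \iota \circ c^1_\X(u_\e),
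\]
which is~\eqref{compat}.
\end{proof}

\begin{prop}\label{coarse}
Let $\X$, $\Y$ be models with birational generic fibers. Then $\Vol(\X)$ and $\Vol(\Y)$ have the same image in the free abelian group on the isomorphism classes of $\C$.
\end{prop}
\begin{proof}
The simplicial chains of $|\X|(V)$ form a bounded complex of projective abelian presheaves on $\C$, with term $\bigoplus_{\dim \sigma = i} \Z[\Hom_\C(-, D_\sigma)]$ in degree $i$. It is naturally quasi-isomorphic to the complex of singular chains. By Lemma~\ref{homotopy} and projectivity, there is a quasi-isomorphism from the complex of $\X$ to that of $\Y$, and its cone is split exact. So in the additive envelope of $\C$ we have
\begin{equation}\label{sums}
\bigoplus_{\sigma \sub \Delta(\X) \text{ even}} D_\sigma \oplus \bigoplus_{\tau \sub \Delta(\Y) \text{ odd}} D_\tau \ \cong \bigoplus_{\sigma \sub \Delta(\X) \text{ odd}} D_\sigma \oplus \bigoplus_{\tau \sub \Delta(\Y) \text{ even}} D_\tau.
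\end{equation}

We compare the summands by a trace, in the manner of Hattori and Stallings. Fix $W \in \C$. For an endomorphism $f$ in $\C$ put $t_W(f) = 1$ if the powers of $f$ are eventually equal to an idempotent $ir$ with $ri = \mathrm{id}_W$, and $t_W(f) = 0$ otherwise. If the powers of $fg$ are eventually $ir$ then those of $gf$ are eventually $(gi)(rf)$, and $(rf)(gi) = \mathrm{id}_W$. So $t_W(fg) = t_W(gf)$. Extending $t_W$ linearly and summing over the diagonal, we obtain a function with the same property on the additive envelope. Its value on the identity of a direct sum is the number of summands isomorphic to $W$. Hence this number is the same on both sides of~\eqref{sums}. In view of (a), this is the assertion.
\end{proof}

\section{The volume in low dimension}\label{s:low}

\begin{lem}\label{rigid}
Let $k$ be perfect and let $S$, $S'$ be smooth proper varieties that are isomorphic in $\C$. If $S$ has a nonzero pluricanonical form then it is birational to a subvariety of $S'$.
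\end{lem}
\begin{proof}
Let $L = k(S)$ and let $\eta \in S(L)$ be the generic point. We first show that $\eta$ is $R$-equivalent only to itself. Let $e : \PP^1_L \fun S$ be a $k$-morphism with $e(0) = \eta$, and let $t$ be the coordinate on $\PP^1_L$. Let $x_1, \ldots, x_r$ be a separating basis of $L/k$ and $\xi_i = e^* x_i \in L(t)$. The matrix $(\partial \xi_i / \partial x_j)$ is the identity at $t = 0$ and hence is invertible.

The sheaf $\Omega^r_{\PP^1_L / k}$ is the sum of a trivial line bundle and of copies of $\mathcal{O}(-2)$, the latter being the summands that involve $dt$. So the pullback of the pluricanonical form does not involve $dt$. Then neither does $d\xi_1 \wedge \cdots \wedge d\xi_r$, and therefore $\partial \xi_i / \partial t = 0$ for all $i$. Thus $\partial / \partial t$ vanishes on $e^* L$. In characteristic $0$ it follows that $e$ is constant. In characteristic $p$ it follows that $e$ factors through $t \efun t^p$. The argument can then be repeated indefinitely, so again $e$ is constant.

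By (b), an isomorphism $S \fun S'$ is represented by a point of $S'(L)$. Let $L' \sub L$ be its residue field. The identity of $S$ factors through the morphism $L \fun L'$. By (b) again, $\eta$ is $R$-equivalent to a point of $S(L')$. Hence $\eta \in S(L')$ and $L' = L$.
\end{proof}

\begin{thm}\label{main}
Let $R_0$ be a discrete valuation ring with residue field $k$. Let $\X$, $\Y$ be proper strictly semistable $R_0$-schemes whose generic fibers are birational and geometrically integral of dimension $n$. Suppose either that $k$ is algebraically closed and $n \leq 4$, or that $k$ is perfect and $n \leq 3$. Then
\[
\Vol(\X) = \Vol(\Y).
\]
In particular, if $\X$ and $\Y$ are smooth then $\X_k$ and $\Y_k$ are birational over $k$.
\end{thm}
\begin{proof}
By Theorem~\ref{once}, the difference of the volumes involves only twice ruled types. By Proposition~\ref{coarse}, it is enough to show that two twice ruled types of dimension $n$ that are isomorphic in $\C$ are equal.

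Suppose that $k$ is algebraically closed and $n \leq 4$. A smooth projective curve or surface all of whose plurigenera vanish is ruled; for surfaces in positive characteristic see~\cite{BM}. So the two types have the form $[S \times \PP^{n - \dim S}]$ and $[S' \times \PP^{n - \dim S'}]$, where $S$ and $S'$ are smooth and projective of dimension at most $2$ and have nonzero pluricanonical forms (a point is allowed). By (a) they are isomorphic in $\C$. By Lemma~\ref{rigid}, applied in both directions, they are birational.

Suppose that $k$ is perfect and $n = 3$. The two types are $[C \times \PP^2]$ and $[C' \times \PP^2]$, where $C$, $C'$ are smooth proper curves that are isomorphic in $\C$. If one of them has positive genus then Lemma~\ref{rigid} applies. Otherwise, note that the field of constants is a functor on $\C$. So we may regard $C$ and $C'$ as conics over the same finite extension $k'$ of $k$, and by (b) each has a point over the function field of the other. Then both $C \times \PP^1$ and $C' \times \PP^1$ are birational to $C \times_{k'} C'$. For $n = 2$ a twice ruled type is determined by its field of constants, and for $n \leq 1$ there are none.
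\end{proof}

\begin{cor}\label{special}
Let $S$ be a noetherian scheme. Let $X$, $Y$ be smooth proper $S$-schemes with geometrically connected fibers of dimension $n \leq 4$. The set of those $s \in S$ over which the geometric fibers of $X$ and $Y$ are birational is stable under specialization. In particular, so is the set of those $s$ over which the geometric fiber of $X$ is rational.
\end{cor}
\begin{proof}
Birationality over an algebraically closed field is not affected by enlarging the field. Every specialization in $S$ is induced by a morphism $\spec R_0 \fun S$, where $R_0$ is a complete discrete valuation ring with algebraically closed residue field. After replacing $R_0$ with its normalization in a finite extension, we may assume that the birational map between the geometric generic fibers is defined over $\Frac R_0$. Now apply Theorem~\ref{main}. For the last assertion take $Y = \PP^n_S$.
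\end{proof}

\begin{thebibliography}{99}

\bibitem{Abh} S.~Abhyankar, \emph{On the valuations centered in a local domain}, Amer. J. Math. \textbf{78} (1956), 321--348.

\bibitem{Ber} V.~G. Berkovich, \emph{Smooth $p$-adic analytic spaces are locally contractible}, Invent. Math. \textbf{137} (1999), 1--84.

\bibitem{BM} E.~Bombieri and D.~Mumford, \emph{Enriques' classification of surfaces in char.~$p$, II}, Complex analysis and algebraic geometry, Iwanami Shoten, 1977, 23--42.

\bibitem{DHM} H.~Derksen, O.~Hadas, and L.~Makar-Limanov, \emph{Newton polytopes of invariants of additive group actions}, J. Pure Appl. Algebra \textbf{156} (2001), 187--197.

\bibitem{dFF} T.~de Fernex and D.~Fusi, \emph{Rationality in families of threefolds}, Rend. Circ. Mat. Palermo \textbf{62} (2013), 127--135.

\bibitem{HS} J.~Hotchkiss and D.~Stapleton, \emph{Complexes of stable birational invariants}, preprint, 2025.

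\bibitem{HK} E.~Hrushovski and D.~Kazhdan, \emph{Integration in valued fields}, Algebraic geometry and number theory, Progr. Math. 253, Birkh\"auser, 2006, 261--405.

\bibitem{KS} B.~Kahn and R.~Sujatha, \emph{Birational geometry and localisation of categories}, with appendices by J.-L. Colliot-Th\'el\`ene and O.~Gabber, Doc. Math., Extra Volume Merkurjev (2015), 277--334.

\bibitem{KT} M.~Kontsevich and Yu.~Tschinkel, \emph{Specialization of birational types}, Invent. Math. \textbf{217} (2019), 415--432.

\bibitem{Kuh} F.-V. Kuhlmann, \emph{Elimination of ramification I: the generalized stability theorem}, Trans. Amer. Math. Soc. \textbf{362} (2010), 5697--5727.

\bibitem{MM} T.~Matsusaka and D.~Mumford, \emph{Two fundamental theorems on deformations of polarized varieties}, Amer. J. Math. \textbf{86} (1964), 668--684.

\bibitem{Miy} M.~Miyanishi, \emph{Lectures on curves on rational and unirational surfaces}, Tata Institute of Fundamental Research, 1978.

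\bibitem{NO} J.~Nicaise and J.~C. Ottem, \emph{A refinement of the motivic volume, and specialization of birational types}, Rationality of varieties, Progr. Math. 342, Birkh\"auser, 2021, 291--322.

\bibitem{NS} J.~Nicaise and E.~Shinder, \emph{The motivic nearby fiber and degeneration of stable rationality}, Invent. Math. \textbf{217} (2019), 377--413.

\bibitem{Yin} Y.~Yin, \emph{Special transformations in algebraically closed valued fields}, arXiv:1006.2467.

\end{thebibliography}

\end{document}
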